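# On scaling limits of random planar maps with prescribed vertex degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the configuration model conditioned to be planar: given $n$ even integers, we sample a uniform planar map whose *vertices* have these degrees. When all degrees are at least four, we prove that these maps, rescaled by $n^{-1/4}$, are always tight in the Gromov–Hausdorff–Prokhorov topology. We then prove that, at an explicit scale, they converge to the Brownian sphere in the Gromov–Prokhorov topology if and only if no vertex has a macroscopic degree. The map and its dual then converge to the same sphere. The convergence holds in the Gromov–Hausdorff–Prokhorov topology when, in addition, the degrees are at least four and have bounded relative variance. The proofs rest on exact formulae for the peeling process with prescribed degrees, and on a short principle which shows that two distances coincide asymptotically as soon as each of them can be explored by peeling at the same speed.

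## 1. Introduction

Le Gall [LG13] and Miermont [Mie13] proved that large random quadrangulations converge to the Brownian sphere. Marzouk [Mar22] determined how far this extends when the degrees of the *faces* are even and prescribed: the limit is the Brownian sphere exactly when no face is macroscopic. The configuration model of random graph theory, however, prescribes the degrees of the *vertices*. The two planar models are dual to each other, but the labelled trees behind these works only record the distances in the first one. This paper is about the second.

### 1.1. Model and main results

For each $n$, let $k_1,\dots,k_n$ be positive integers, which depend on $n$ and are not all equal to $1$. Let $G_n$ be a uniform rooted planar map with vertices $1,\dots,n$, in which vertex $i$ has degree $2k_i$. Up to the rooting, this is the configuration model conditioned to be connected and of genus zero. We write $d_G$ for its graph distance and $p_{\rm unif}$ for the uniform law on its vertices.

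Our first result has no assumption beyond a minimal degree.

**Theorem 1.** *Suppose that all degrees are at least $4$. There exist universal constants $C,c>0$ such that*
$$\mathbf P\big(\operatorname{diam}(G_n)\ge x\,n^{1/4}\big)\le Ce^{-cx}\qquad(x\ge0).$$
*Moreover, the sequence $(V(G_n),n^{-1/4}d_G,p_{\rm unif})$ is tight in the Gromov–Hausdorff–Prokhorov topology.*

To describe the limit, put $u_k=4^{-k}\binom{2k}{k}$ and $w(k)=k+\frac{2k-1}{2u_k}$, which is of order $k^{3/2}$. Set
$$\sigma_n^2=\sum_i k_i(k_i-1),\qquad \Delta_n=\max_i k_i,\qquad \Gamma_n=\sum_i w(k_i),$$
$$\alpha_n=\sqrt{\frac{2\sigma_n}{3}},\qquad \beta_n=\sqrt{\frac38}\,\frac{\Gamma_n}{\sigma_n^{3/2}},\qquad \mu_n(i)=\frac{k_i(k_i-1)}{\sigma_n^2}.$$

The dual map $M_n$ of $G_n$ is the model of [Mar22]. Let $d_M$ be its graph distance; for two faces $i,j$, we let $d_M(i,j)$ be the distance between their sets of vertices. By [Mar22, Theorem 2], if $\Delta_n/\sigma_n\to0$ then $(V(M_n),\alpha_n^{-1}d_M,p_{\rm unif})$ converges in distribution, in the Gromov–Hausdorff–Prokhorov topology, to the Brownian sphere $\mathscr M$. We keep this normalisation of $\mathscr M$.

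**Theorem 2.** *The convergence in distribution*
$$\big(V(G_n),\beta_n^{-1}d_G,\mu_n\big)\longrightarrow\mathscr M$$
*holds in the Gromov–Prokhorov topology if and only if $\Delta_n/\sigma_n\to0$. In this case, if $U,U'$ are independent samples from $\mu_n$, then $\beta_n^{-1}d_G(U,U')-\alpha_n^{-1}d_M(U,U')\to0$ in probability.*

Distances in $G_n$ are thus asymptotically $\beta_n/\alpha_n=3\Gamma_n/(4\sigma_n^2)$ times those in its dual.

A stronger topology needs a further assumption. Take $m$ vertices of degree $2m^2$ and $m^4$ vertices of degree $2$. Then $\Delta_n/\sigma_n\to0$ and $\beta_n\asymp m^{1/4}$, but some $m$ vertices of degree $2$ must lie consecutively on a path, so the diameter is at least $m/2$.

**Theorem 3.** *Suppose that all degrees are at least $4$, that $\Delta_n/\sigma_n\to0$, and that $n\sum_ik_i^2=O\big((\sum_ik_i)^2\big)$. Then $\beta_n\asymp n^{1/4}$, and the convergence in distribution*
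$$\big(V(G_n),\beta_n^{-1}d_G,p_{\rm unif}\big)\longrightarrow\mathscr M$$
*holds in the Gromov–Hausdorff–Prokhorov topology.*

In particular, the exponent in Theorem 1 is sharp. Theorem 3 covers all bounded sequences of even degrees at least $4$. It also covers $2k$-regular maps, where $k\ge2$ may vary arbitrarily with $n$; then $\beta_n=\sqrt{3/8}\;w(k)\,(k(k-1))^{-3/4}n^{1/4}$. For $k=2$, the ratio $\beta_n/\alpha_n$ equals $9/4$.

A Boltzmann map is uniform given its degrees, whose behaviour is described in [Mar22, Section 6.3]. Hence Theorem 2 applies to the duals of size-conditioned critical bipartite Boltzmann maps in the whole Gaussian domain of attraction. Theorem 3 applies to them when the variance is finite and there is no face of degree $2$.

### 1.2. Earlier work

Curien & Le Gall [CLG19] proved that primal and dual distances are asymptotically proportional in triangulations, which gives the scaling limit of cubic maps. Their method combines subadditivity with a skeleton decomposition specific to the model. It was adapted by Lehéricy [Leh22] to first-passage percolation on quadrangulations and general maps, and by Carrance [Car21] to Eulerian triangulations. For generic Boltzmann maps, proportionality is recorded as a conjecture in [Kam24, Section 1.1].

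Dual distances *from one point* in Boltzmann maps have been studied by peeling [CLG17, BC17, BCR24]. Curien & Marzouk [CM20] compared different explorations up to multiplicative constants. Stufler [Stu26] recently transferred scaling limits between maps and their cores, without constraints on the degrees.

We know of no earlier scaling limit or diameter bound for general prescribed vertex degrees. Theorem 1 is a counterpart for maps of the bound of Addario-Berry & Donderwinkel [ABD24] on the height of trees with prescribed degrees.

### 1.3. Strategy of the proof and further discussion

We explore $M_n$ with Budd's peeling process [Bud16], which was used for prescribed degrees in [BL22]. One algorithm reveals the balls of $G_n$, and another reveals those of $M_n$. We show that both radii follow the same clock, which depends only on the perimeter and on the set of unexplored faces.

The law of this clock does not depend on the algorithm, so the two distances have the same asymptotic *law*. Our main observation, Lemma 3, is that they must then be close *on the same map*. We expand their squared difference as a telescopic sum, and evaluate the two halves of this sum with two different algorithms. Theorem 1 comes instead from a Lyapunov function for the same exploration.

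We do not treat odd degrees, and we do not identify the limits in the presence of macroscopic vertices.

### 1.4. Organisation of the paper

Section 2 introduces the peeling process, proves the comparison principle and states three estimates. Section 3 deduces the theorems from these estimates, which are proved in Sections 4 and 5. The exact computations are in the appendix.

We usually drop the index $n$, and we write $\nabla Z_s=Z_{s+1}-Z_s$. The constants $C,c>0$ may change from line to line and are universal unless stated otherwise.

## 2. Peeling maps with a prescribed degree sequence

### 2.1. The peeling process

A *disk with state* $(p,I)$ is a planar map with an outer face of degree $2p$, rooted at one of its sides, and with inner faces labelled by $I$, face $i$ having degree $2k_i$. It has $N=p+\sum_{i\in I}k_i$ edges and $p+1+\sum_{i\in I}(k_i-1)$ vertices. We write $\sigma^2(I)$ and $\Gamma(I)$ for the sums $\sigma^2$ and $\Gamma$ restricted to $I$.

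A disk carries a *target*, which is an inner face or a vertex. Let $\ell$ be the half-degree of a target face, and $\ell=0$ for a target vertex. Let $S$ be $I$ deprived of the target.

A peeling step deletes the edge that carries a chosen side of the outer face. There are two cases.

* The other side belongs to an inner face $i$. This face is *discovered*, and the state becomes $(p+k_i-1,I\setminus\{i\})$.
* The edge is a bridge. We keep the component that contains the target and *discard* the other one. If the latter has half-perimeter $j$, then $p$ becomes $p-1-j$. Its contour either *follows* or *precedes* the peeled side along the outer face.

The exploration ends when $p=0$ or when the target face is discovered. In the second case we agree that $I$ becomes empty and that $p$ is unchanged.

We view $M_n$ as a disk $\mathfrak m_0$ by declaring one face, the *source*, to be the outer face. Successive steps produce disks $\mathfrak m_s$ with states $X_s=(P_s,I_s)$. Let $\mathcal F_s$ be generated by the outcomes of the first $s$ steps, including the discarded disks. These outcomes determine an explored map with one hole, and $\mathfrak m_0$ is recovered by gluing $\mathfrak m_s$ in this hole [Bud16, Cur23]. An *algorithm* chooses the next side as a function of the outcomes so far.

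Gluing any other targeted disk with state $X_s$ in the hole gives the same outcomes. Hence, given $\mathcal F_s$, the disk $\mathfrak m_s$ rooted at the chosen side is uniform with state $X_s$. Likewise, a discarded disk is uniform given its state and the past. By induction on $s$:
$$\text{the law of }\ (X_0,\dots,X_s,\ \mathfrak m_s\text{ rooted at the chosen side})\ \text{ does not depend on the algorithm.}\tag{1}$$

Consider one step from a state $(p,I)$ with $p\ge1$ and $N\ge2$. Let $J$ have the discrete arcsine law $\mathbf P(J=j)=u_ju_{p-1-j}$ for $0\le j\le p-1$, and put $J'=p-1-J$. Define
$$\gamma=\frac1{2pu_p(N-1)}\asymp\frac1{N\sqrt p},\qquad \kappa_j=(p+\ell)(p+\ell-1)\,\frac{p-1-j}{p-1-j+\ell}.$$
The fraction in $\kappa_j$, here and below, is read as $1$ when $\ell=0$.

**Lemma 1.**

*(a) A face $i\in I$ is discovered with probability $\gamma(p+k_i-1)\,u_{p+k_i-1}/u_{k_i}$. Moreover $u_{p+k-1}/u_k=\mathbf E[k/(J+k)]$ for every $k\ge1$.*

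*(b) A disk of half-perimeter $j$ is discarded with probability*
$$\frac{\gamma\,\mathbf P(J=j)}{j+1}\Big(\kappa_j+(p-1-j)\sum_{i\in S}\frac{k_i(k_i-1)}{j+k_i}\Big),$$
*and it is equally likely to follow or to precede the peeled side.*

*(c) The probability that this happens and that the discarded disk contains a given face $i\in S$ is*
$$\gamma\,\mathbf P(J=j)\,(p+\ell+k_i-1)\,\frac{j}{j+k_i}\cdot\frac{p-1-j}{p-1-j+\ell}.$$

*(d) If $\ell=0$, the probability that this happens and that the discarded disk contains two given faces is $\gamma\,\mathbf P(J=j)\,j$.*

We measure the size of a step by $\zeta=\min\{1,(1+|\nabla P|)/p\}$. We write $F[x,y,z]$ for a second divided difference, and we say that a face is *removed* when it leaves $I$.

**Lemma 2.**

*(a) For every function $f$, with $F(x)=xf(x)$,*
$$\mathbf E[\nabla f(P)]=\gamma\sum_{i\in S}k_i(k_i-1)\,\mathbf E\,F[J',p,p+k_i-1]-\gamma\,\mathbf E\Big[\kappa_J\frac{f(p)-f(J')}{J+1}\Big].$$
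*In particular, $\mathbf E[\nabla P]=\gamma(\sigma^2(I)-p(p-1))$ when $\ell=0$.*

*(b) Let $f_L(x)=\sqrt{x/(x+L)}$. For every integer $k$ with $1\le k\le L$,*
$$\mathbf E[\nabla f_L(P)]\ge\frac{c\gamma\,\mathbf 1_{\{p\le L\}}}{\sqrt{L(p+k)}}\sum_{i\in S}(k_i\wedge k)\big((k_i\wedge k)-1\big)-\gamma(p+\ell).$$

*(c) We have $\mathbf E[\zeta]\le C\gamma\big(p+\ell+\sum_{i\in S}k_i^{3/2}(p+k_i)^{-1/2}\big)$. If $\ell=0$ and $p\ge\Delta$, then*
$$\mathbf E[\zeta^2]\le C\gamma\big(\Delta p^{-3/2}\Gamma(I)+p+\sigma^2/p\big).$$

*(d) If $\ell=0$, a face $i$ is removed with probability $\gamma(p+k_i-1)$, and two given faces are both removed with probability $\gamma(p-1)/2$. If $\ell\ge1$, each face of $S$ is removed with probability at least $\gamma(p+\ell)/4$.*

Both lemmas are proved in the appendix.

### 2.2. Two algorithms

Let $H_s$ be the graph distance in $\mathfrak m_s$ from the outer face to the target. For a target face, let $A_s$ be the distance from the outer face to the target in the dual of $\mathfrak m_s$. Both are set to $0$ at the end of the exploration. They are non-increasing in $s$ and do not depend on the root, and $A_s-A_{s+1}\le1$. For source $i$ and target $j$, we have $A_0=d_G(i,j)$ and $H_0=d_M(i,j)$.

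**Layers of $G_n$.** This is the algorithm of [BC17]. The *height* of a side of the outer face of $\mathfrak m_s$ is the $d_G$-distance from the source to the face of $M_n$ that carries this side. The algorithm maintains the following property: the sides of least height $h_s$, called *old*, form an arc, and all other sides have height $h_s+1$. It peels the first side of this arc.

A path of $G_n$ from the source into $I_s$ must cross a side of the outer face. So a newly discovered face is at distance exactly $h_s+1$. Thus the heights are adapted and the property persists. For the same reason, before the end of the exploration,
$$0\le A_0-A_s-h_s\le1.\tag{2}$$

Let $y_s\in(0,1]$ be the proportion of old sides, and put $Y_s=h_s-y_s$. Both $h$ and $Y$ are frozen at the last step. Let $e_s=2j+2$ if a disk of half-perimeter $j$ that follows the peeled side is discarded, and $e_s=1$ otherwise. Put
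$$\xi_s=\frac{e_s/2+y_s\nabla P_s}{P_s}.$$
Always $|\nabla Y_s|\le1$ and $|\xi_s|\le2(1+|\nabla P_s|)/P_s$. A step with $\zeta_s<1/2$, other than the last one, is of one of three kinds.

* **Ordinary.** Exactly $e_s$ old sides disappear. Then $\nabla Y_s=\xi_sP_s/P_{s+1}=\xi_s+O(\zeta_s^2)$.
* **Forward overflow.** The sides lost after the peeled one extend beyond the old arc. Then $h$ increases by one, and $\nabla Y_s=y_s\le\zeta_s$.
* **Backward overflow.** The sides lost before the peeled one reach the other end of the old arc. Then $1-y_s\le\zeta_s$ and $\nabla Y_s=y_s-1\ge\xi_sP_s/P_{s+1}$.

In particular,
$$|\nabla Y_s|\le C\zeta_s\qquad\text{and}\qquad h_s\le C\sum_{t<s}\zeta_t.\tag{3}$$

**Layers of $M_n$.** As in [CM20], let $r_s$ be the distance in the explored map from the source to the hole, and peel a side incident to a vertex that realises it. Then $r_s$ is adapted. It equals the distance in $M_n$ from the source to $\mathfrak m_s$, so it is non-decreasing. We set $r_s=H_0$ at the end of the exploration.

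Let $\omega$ be the largest oscillation, over the vertices of a face of $M_n$, of the distance to the target. Then
$$0\le H_0-H_s-r_s\le\omega\qquad\text{and}\qquad 0\le H_s-H_{s+1}\le\omega.\tag{4}$$
Indeed, a path from the source to the target must meet the boundary of $\mathfrak m_s$. Conversely, each vertex of this boundary lies on the source or on a discovered face, and such a face has a vertex within distance $r_s$ of the source. The second bound holds for any algorithm, since the new boundary vertices lie on a face that touches the old boundary.

### 2.3. A comparison principle

**Lemma 3.** *Let $\Phi_s$ and $\Psi_s$ be nonnegative functions of the unrooted targeted disk $\mathfrak m_s$, both non-increasing in $s$. Let $\tau$ be non-decreasing, with $\tau_0=0$ and with $\tau_{s+1}$ a function of $X_0,\dots,X_s$. Let $T$ be a stopping time of $X$, no later than the end of the exploration. Put*
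$$\varepsilon_\Phi=\mathbf E\Big[1\wedge\max_{s\le T}|\Phi_0-\Phi_s-\tau_s|\Big],$$
*computed with one algorithm, and define $\varepsilon_\Psi$ likewise with a possibly different algorithm. Then*
$$\mathbf E\big[(e^{-\Phi_0}-e^{-\Psi_0})^2\big]\le\mathbf E\big[(e^{-\Phi_T}-e^{-\Psi_T})^2\big]+10(\varepsilon_\Phi+\varepsilon_\Psi).$$

*Proof.* Let $\varphi_s=e^{-\Phi_s-\tau_s}$ and $\psi_s=e^{-\Psi_s-\tau_s}$. Each is a product of two monotone sequences in $[0,1]$, so it has total variation at most $2$. Hence $z_s=\varphi_s-\psi_s+\varphi_{s+1}-\psi_{s+1}$ is bounded by $2$ and has total variation at most $8$. We have
$$(\varphi_T-\psi_T)^2-(\varphi_0-\psi_0)^2=\sum_{s<T}z_s\nabla\varphi_s-\sum_{s<T}z_s\nabla\psi_s.$$

The variable $\mathbf 1_{\{s<T\}}z_s\nabla\varphi_s$ is a function of $X_0,\dots,X_s$ and of the rooted disk $\mathfrak m_s$. By (1), the expectation of the first sum does not depend on the algorithm. The same is true of the second sum and of the left-hand side.

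Summation by parts bounds the first sum in absolute value by $10\max_{s\le T}|\varphi_s-\varphi_0|$. Evaluating with the first algorithm, its expectation is at most $10\varepsilon_\Phi$ in absolute value. We evaluate the second sum with the second algorithm. Finally, $|\varphi_T-\psi_T|\le|e^{-\Phi_T}-e^{-\Psi_T}|$. ∎

### 2.4. The main estimates

The first two estimates hold uniformly over the degree sequences.

**Proposition 1.** *Consider a uniform disk, with any perimeter and with $m$ inner faces, at most $K$ of which have degree $2$. For any target face, $\mathbf E[A_0]\le Cm^{1/4}+K$.*

**Proposition 2.** *For every $\varepsilon>0$ there exists $\delta>0$ such that the following holds for $n$ large enough. If all degrees are at least $4$, then for each vertex $i$, with probability at least $1-\varepsilon$, the ball of $G_n$ with centre $i$ and radius $\varepsilon n^{1/4}$ contains at least $\delta n$ vertices.*

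For the third estimate, assume that $\Delta/\sigma\to0$. Call a face $i$, depending on $n$, *typical* if $\mu\{j:k_j\le k_i\}$ is bounded away from $0$. Take a typical source, of half-degree $P_0$. Let $a^1=\mu,a^2,\dots,a^5$ be the probability measures on $\{1,\dots,n\}$ that are proportional respectively to
$$k_i(k_i-1),\qquad k_i-1,\qquad w(k_i),\qquad k_i(k_i-1)\mathbf 1_{\{k_i\le P_0\}},\qquad 1.$$
All their atoms are $O(\Delta^2/\sigma^2)$. Also $\beta\ge c\sqrt{\sigma/\Delta}\to\infty$. For $\delta\in(0,1)$, define
$$T=\inf\{s:\min_qa^q(I_s)<\delta\},\qquad\tau_s=\sum_{t<s}\frac{\sigma^2(I_t)}{3\alpha P_t(N_t-1)}.$$

**Proposition 3.** *For any target face other than the source, the following quantities tend to $0$ in probability:*

*(a) $\max_{s\le T}\max_{q,q'}|a^q(I_s)-a^{q'}(I_s)|$;*

*(b) $\max_{s\le T}|\beta^{-1}(A_0-A_s)-\tau_s|$, when peeling along the layers of $G_n$;*

*(c) $\max_{s\le T}|\alpha^{-1}(H_0-H_s)-\tau_s|$, when peeling along the layers of $M_n$.*

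## 3. Convergence of random maps

### 3.1. Tightness

*Proof of Theorem 1.* Fix a set $Q$ of $K$ vertices. Let $R=\max_id_G(i,Q)$, and let $n_r$ be the number of vertices at distance greater than $r$ from $Q$. Let $\mathcal G_r$ be generated by the submap formed by the other vertices, the edges with an endpoint at distance less than $r$, and the remaining half-edges of these vertices, left dangling. This submap has at most $K$ components.

For each face of each component, attach the dangling half-edges in this face, if any, to a new vertex. The degree of a new vertex is even, because the vertices of $G_n$ inside the face have even degrees. The new vertices and the unexplored part of $G_n$ form a collection of connected planar maps. Each of them contains between $1$ and $K$ new vertices.

Replacing these maps by any others with the same vertices and degrees preserves connectedness, the Euler characteristic and the explored submap. They are therefore uniform given $\mathcal G_r$ and their vertex sets. We apply Proposition 1 to their duals, with a new vertex as the outer face. For every vertex $i$ at distance greater than $r$ from $Q$, this gives
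$$\mathbf E[d_G(i,Q)-r\mid\mathcal G_r]\le C_1(n_r^{1/4}+K).$$

Put $r_0=r$ and $r_{j+1}=r_j+\lceil16C_1(n_{r_j}^{1/4}+K)\rceil$. By Markov's inequality, $\mathbf E[n_{r_j}\mid\mathcal G_r]\le16^{-j}n_r$. Since $(R-r)^+\le\sum_j(r_{j+1}-r_j)\mathbf 1_{\{n_{r_j}\ge1\}}$, Jensen's inequality yields
$$\mathbf E[(R-r)^+\mid\mathcal G_r]\le C\big(n_r^{1/4}+K\log(2+n_r)\big).\tag{5}$$

For $K=1$, we get $\mathbf P(R>r+Cn^{1/4}\mid\mathcal G_r)\le\frac12\mathbf 1_{\{R>r\}}$. Iterating this bound proves the tail estimate.

Now let $Q=Q_K$ consist of $K$ independent uniform vertices, and take $r=\lfloor\varepsilon n^{1/4}\rfloor$. Proposition 2 gives $\mathbf E[n_r]\le n(\varepsilon+(1-\delta)^K)$. By (5),
$$\lim_{K\to\infty}\limsup_{n\to\infty}\ n^{-1/4}\,\mathbf E\big[\max_id_G(i,Q_K)\big]=0.\tag{6}$$
The diameter and the covering numbers are thus tight, which proves the theorem. ∎

### 3.2. The geometry of the dual map

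We use the following facts from [Mar22, Sections 2 and 3]. The map $M_n$, pointed at a uniform vertex, is coded by a labelled plane tree whose internal vertices are the faces of $M_n$. Its sequence of offspring numbers in depth-first order is a cyclic shift of a uniformly permuted sequence. This order provides a list $x_0,\dots,x_E$ of vertices of $M_n$, in which the entry of an internal vertex is incident to the corresponding face.

If $\Delta/\sigma\to0$, then $(s,t)\mapsto\alpha^{-1}d_M(x_{\lfloor Es\rfloor},x_{\lfloor Et\rfloor})$ converges in distribution, for the uniform topology, to a continuous pseudo-distance on $[0,1]$. The quotient space, with the image of Lebesgue measure, is $\mathscr M$.

We also use a standard consequence of the bijection of [BDG04]. Around any given face, the distances to a uniform vertex have the increments of a uniform bridge with $\pm1$ steps.

**Lemma 4.** *Assume that $\Delta/\sigma\to0$.*

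*(a) For a uniform target vertex, $\mathbf E[\omega^2]=o(\alpha^2)$. Moreover, the largest diameter of a face of $M_n$ is $o(\alpha)$ in probability.*

*(b) Sample finitely many independent faces, each from a deterministic law whose largest atom tends to $0$. Their matrix of distances $\alpha^{-1}d_M$ converges in distribution to that of independent points of $\mathscr M$.*

*(c) For every $\varepsilon>0$ there exists $\delta>0$ such that, for $n$ large, with probability at least $1-\varepsilon$, every face $i$ satisfies $\mu\{j:d_M(i,j)<\varepsilon\alpha\}>\delta$.*

*Proof.* Sixth moments of bridges give $\mathbf E[\omega^6]\le1+C\sum_{k_i\ge2}k_i^3\le C\Delta\sigma^2=o(\alpha^6)$. Suppose that a face has two vertices at distance at least $\varepsilon\alpha$. Then $\omega\ge\varepsilon\alpha/2$ whenever the target is within distance $\varepsilon\alpha/4$ of one of them. The smallest mass of a ball of this radius is bounded away from $0$ in probability, because the measure of $\mathscr M$ has full support. This proves (a).

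Consider a law on the faces whose largest atom tends to $0$. Its image under the rescaled position in the list converges in probability to Lebesgue measure. Indeed, this follows from a variance bound before the cyclic shift, and it is preserved by the shift. Together with (a) and the uniform convergence recalled above, this gives (b) and (c). ∎

### 3.3. Convergence towards the Brownian sphere

Under the assumptions of Theorem 3 we have $\beta\asymp n^{1/4}$. Indeed, Hölder's inequality gives $n^{-1/2}(\sum k_i)^{3/2}\le\sum k_i^{3/2}\le n^{1/4}(\sum k_i^2)^{3/4}$, and $\sigma^2\asymp\sum k_i^2\asymp n^{-1}(\sum k_i)^2$.

**Proposition 4.** *Assume that $\Delta/\sigma\to0$. Let $i$ be a typical face and let $j\ne i$. Suppose either that $j$ is typical, or that the assumptions of Theorem 3 hold. Then $\beta^{-1}d_G(i,j)-\alpha^{-1}d_M(i,j)\to0$ in probability.*

*Proof.* Explore from $i$ towards $j$, and apply Lemma 3 to $\Phi=A/\beta$ and $\Psi=H/\alpha$. By Proposition 3, $\varepsilon_\Phi$ and $\varepsilon_\Psi$ tend to $0$, and $\Psi_0$ is tight. It therefore suffices to show that $\Phi_T$ and $\Psi_T$ tend to $0$ in probability as $n\to\infty$ and then $\delta\to0$. By Proposition 3(a), we may assume that $\mu(I_T)\le2\delta$ and $|I_T|\le2\delta n$.

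Every face at $d_M$-distance less than $H_T$ from $j$ belongs to $I_T$. So $\Psi_T$ is small by Lemma 4(c).

Under the assumptions of Theorem 3, Proposition 1 gives $\mathbf E[A_T\mid\mathcal F_T]\le C(2\delta n)^{1/4}$, so $\Phi_T$ is small too.

Suppose instead that $j$ is typical. Consider a second exploration, from $j$ towards $i$, whose quantities we mark with a prime. Take $\delta<1/8$, and let $\theta$ be the first time that $\mu(I'_s)<1-3\delta$. We apply Proposition 3 to this exploration with threshold $1/2$. By part (a), with high probability $1\le\theta\le T'$.

Along the layers of $M_n$, the faces at distance less than $r'_{\theta-1}$ from $j$ lie outside $I'_{\theta-1}$, so they have mass at most $3\delta$. By Lemma 4(c), $r'_{\theta-1}/\alpha$ is small when $\delta$ is small. By (4) and Proposition 3(c), so is $\tau'_{\theta-1}$. The law of $\tau'_{\theta-1}$ does not depend on the algorithm. Hence, by (2) and Proposition 3(b), $h'_{\theta-1}/\beta$ is small when the second exploration follows the layers of $G_n$.

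We claim that $A_T\le h'_{\theta-1}+1$. Otherwise, $j$ and all the faces discovered by the second exploration up to time $\theta$ belong to $I_T$. In $G_n$, these faces separate $i$ from the faces of the disks that this exploration has discarded. The complement of $I_T$ is connected in $G_n$ and contains $i$, so it is contained in $I'_\theta$. Thus $\mu(I'_\theta)\ge1-2\delta$, which contradicts the definition of $\theta$. ∎

*Proof of Theorem 2.* Gromov–Prokhorov convergence means convergence in distribution of the distance matrices of independent samples.

If $\Delta/\sigma\not\to0$, then two samples from $\mu$ coincide with probability bounded away from $0$ along a subsequence. Two independent points of $\mathscr M$ are almost surely distinct, so the convergence fails.

Suppose that $\Delta/\sigma\to0$. Samples from $\mu$ are then distinct with high probability. A sample $U$ satisfies $\mu\{j:k_j\le k_U\}\ge\eta$ with probability at least $1-\eta$. Proposition 4 holds for every deterministic choice of faces, so it applies to these samples. We conclude by Lemma 4(b). ∎

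*Proof of Theorem 3.* Let $U_1,\dots,U_q$ be uniform and let $W_1,\dots,W_K$ have law $\mu$, all independent. By Proposition 4, each $\beta^{-1}d_G(W_j,U_i)-\alpha^{-1}d_M(W_j,U_i)$ tends to $0$ in probability.

Fix $\varepsilon>0$. By Lemma 4(b), if $K$ is large then, with high probability, each $U_i$ is within $d_M$-distance $\varepsilon\alpha$ of some $W_j$. By the triangle inequality and Lemma 4(a), the numbers $\beta^{-1}d_G(U_i,U_{i'})$ and $\alpha^{-1}d_M(U_i,U_{i'})$ then differ by at most $2\varepsilon+o(1)$. This proves Gromov–Prokhorov convergence for the uniform measure.

By (6) and Proposition 2, for each $\varepsilon>0$ the smallest mass of a ball of radius $\varepsilon\beta$ is bounded away from $0$ in probability. This lower mass bound upgrades the convergence to the Gromov–Hausdorff–Prokhorov topology [ALW16]. ∎

## 4. Universal bounds on distances

In this section we peel along the layers of $G_n$, and we write $m_s=|S_s|$.

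### 4.1. A Lyapunov function

**Lemma 5.** *Suppose that $k_i\ge2$ for all $i\in S_0$. Let $\theta$ be a stopping time such that $m_s\ge1$ for $s<\theta$. For every $a\in(0,1]$,*
$$\mathbf E[h_\theta]\le C\big(\sqrt a\,m_0^{1/4}+\log(2+m_0)\big)+Ca^{-2}\,\mathbf E\sum_{s<\theta}\gamma_s(P_s+\ell)\,m_s^{1/4}.$$

*Proof.* Consider a state with $m=|S|\ge1$. Let $k_{(1)}\ge\dots\ge k_{(m)}$ be the half-degrees in $S$. Set
$$x_r=\max\{1,a\sqrt r\},\qquad L_r=x_rk_{(r)},\qquad c_r=\frac{\sqrt{x_r}}{r},\qquad V(p,S)=\sum_{r\le m}c_r\big(1-f_{L_r}(p)\big),$$
and $V(p,\emptyset)=0$. We have $0\le V\le\sum_{r\le m}c_r\le1+\log m+4\sqrt a\,m^{1/4}$.

Removing faces lowers each $k_{(r)}$ and the number of terms, so it lowers $V$. Therefore
$$-\mathbf E[\nabla V]\ge\sum_{r\le m}c_r\,\mathbf E[\nabla f_{L_r}(P)],$$
where the $L_r$ are kept fixed on the right.

Write $\rho_r=k_{(r)}^{3/2}(p+k_{(r)})^{-1/2}$, and apply Lemma 2(b) with $k=k_{(r)}$. The sum there is at least $rk_{(r)}^2/2$. So if $p\le L_r$, the first term of that bound is at least $c\gamma\rho_r/c_r$. If $p>L_r$, then $\rho_r/c_r\le pr/x_r^2\le p/a^2$. In both cases, taking $c\le1$,
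$$\mathbf E[\nabla f_{L_r}(P)]\ge c\gamma\rho_r/c_r-2a^{-2}\gamma(p+\ell).$$

We multiply by $c_r$, sum over $r$, and compare with Lemma 2(c). This gives
$$\mathbf E[\zeta]\le-C\,\mathbf E[\nabla V]+Ca^{-2}\gamma(p+\ell)\,m^{1/4}.$$
The lemma follows by summing over the steps before $\theta$ and using (3). ∎

*Proof of Proposition 1.* Collapse the inner faces of degree $2$, other than the target, into edges. The resulting disk is uniform, since all reduced disks have the same number of preimages. This operation lowers $A_0$ by at most $K$. We may thus assume that $k_i\ge2$ on $S_0$.

Let $\theta$ be the first time that $S_s$ is empty. By (2), $A_0\le h_\theta+2$. By concavity and Lemma 2(d), for $s<\theta$,
$$\mathbf E\big[m_s^{1/4}-m_{s+1}^{1/4}\mid\mathcal F_s\big]\ge\gamma_s(P_s+\ell)\,m_s^{1/4}/16.$$
The last expectation in Lemma 5 is therefore at most $16m_0^{1/4}$. We conclude by taking $a=1$. ∎

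### 4.2. The volume of balls

*Proof of Proposition 2.* Explore from $i$ towards a uniform vertex of $M_n$. Fix a small $t>0$, put $\eta=t^4$, and let $n$ be large. Define
$$g_s=\frac{\gamma_s}{n}\sum_{j\in I_s}(P_s+k_j-1).$$
By Lemma 2(d), $ng_s$ is the conditional mean number of faces removed at step $s$.

Let $\theta$ be the first time $s$ that $g_0+\dots+g_{s-1}\ge t$ or $m_s<n/2$. Before $\theta$ we have $\gamma_sP_s\le2g_s\le Cn^{-1/2}$, so $\sum_{s<\theta}g_s\le2t$. Markov's inequality gives $\mathbf P(m_\theta<n/2)\le5t$. Lemma 5 with $a=t^{1/3}$ gives
$$\mathbf E[h_\theta]\le C\big(t^{1/6}n^{1/4}+\log n\big).\tag{7}$$

Let $W_s$ be the number of faces removed at step $s$ if this step discovers a face or discards a disk of half-perimeter at most $\eta P_s$. Let $W_s=0$ otherwise. With $p=P_s$, we have $\pi:=\mathbf P(J\le\eta p)\ge c\sqrt\eta$. Lemma 1 gives
$$\mathbf E[W_s\mid\mathcal F_s]\ge\pi ng_s,\qquad \mathbf E[W_s(W_s-1)\mid\mathcal F_s]\le m_s^2\gamma_s\eta p\pi\le\eta n\,\mathbf E[W_s\mid\mathcal F_s].$$
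Hence $W'_s=W_s\mathbf 1_{\{W_s\le4\eta n\}}$ has conditional mean at least $\pi ng_s/2$. It follows that
$$\mathbf E\big[e^{-W'_s/(4\eta n)}\mid\mathcal F_s\big]\le e^{-cg_s/\sqrt\eta}.$$
The associated supermartingale shows that $\sum_{s<\theta}W'_s\ge\eta n$ with probability at least $1-5t-Ce^{-c/t}$.

Consider the faces counted by $W'$ before $\theta$, up to the step at which this sum first reaches $\eta n$. There are at most $5\eta n$ of them. Each is at distance at most $h_\theta+1$ from $i$, plus its *depth* if it was discarded. Here the depth is the dual distance to the outer face of its discarded disk.

Each such disk is uniform and has at most $4\eta n$ inner faces. By Proposition 1, the expected number of these faces with depth greater than $\varepsilon n^{1/4}/2$ is at most $C\eta n\,t/\varepsilon$. With probability at least $1-Ct/\varepsilon$, there are thus at most $\eta n/2$ of them. In view of (7), the claim follows with $\delta=\eta/2$ once $t$ is small enough. ∎

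## 5. Laws of large numbers for the layers

We now prove Proposition 3. Until Section 5.4, the target is a uniform *vertex*. The constants may depend on $\delta$ and on the lower bound in the definition of a typical source. For $s<T$ we have
$$\nabla\tau_s\asymp\gamma_s\,\sigma^{3/2}P_s^{-1/2}.\tag{8}$$
Given $\varepsilon\in(0,1)$, we call a step $s<T$ *thin* if $P_s\le\varepsilon\sigma$, and *thick* otherwise.

We repeatedly use Lenglart's inequality. A sum of nonnegative adapted terms is tight, or small, in probability when its compensator is. The same holds for a martingale in terms of its predictable quadratic variation.

### 5.1. The clock and the unexplored faces

**Lemma 6.** *We have $\mathbf E\sum_{s<T}\gamma_s(P_s+\sigma)\le C$. The sum of $\nabla\tau_s$ over the thin steps tends to $0$ in probability as $n\to\infty$ and then $\varepsilon\to0$. Finally, $\tau_T$ is tight and $\max_{s<T}\nabla\tau_s\to0$ in probability.*

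*Proof.* By Lemma 2(d), the mean decrease of $\mu(I_s)$ at a step $s<T$ is at least $\delta\gamma_sP_s$. So $\mathbf E\sum_{s<T}\gamma_sP_s\le1/\delta$. Since $f_L$ is bounded, Lemma 2(b) with $L=\sigma$ and $k=\Delta$ then bounds $\mathbf E\sum_{s<T}\gamma_s\sigma\mathbf 1_{\{P_s\le\sigma\}}$. This proves the first claim.

Next, use Lemma 2(b) with $L=\varepsilon\sigma$ and $k=P_0$. The sum there is at least $c\sigma^2$, because the source is typical and $a^4(I_s)\ge\delta$. Hence
$$\mathbf E\sum_{s\text{ thin}}\gamma_s\,\sigma^{3/2}(P_s+P_0)^{-1/2}\le C\sqrt\varepsilon.$$
By (8), the second claim follows once we show that, for each $K>1$,
$$\mathbf P\big(\min_{s<T}P_s\le P_0/K\big)\le1/K+o(1).\tag{9}$$

We may assume that $L=P_0/K\ge1$. Apply Lemma 2(a) to $f(x)=\min\{1,L/x\}$, with $f(0)=1$. The function $F(x)=\min\{x,L\}$ is concave, so the first term there is nonpositive. For $p>L$ we have $f(J')-f(p)\le f(J')(J+1)/p$. The identity in Lemma 1(a) gives $\mathbf E f(J')\le C\sqrt{L/p}$. Hence
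$$\mathbf E[\nabla f(P)]\le C\gamma\sqrt{pL}\le C\gamma(p+\sigma)\sqrt{\Delta/\sigma}.$$
Optional stopping and the first claim yield (9).

At a thick step, $\nabla\tau_s\le C_\varepsilon\gamma_sP_s\le C_\varepsilon N_s^{-1/2}$, and $N_s\ge\delta n$. The last two claims follow. ∎

**Lemma 7.** *For all $q,q'$, we have $\max_{s\le T}|a^q(I_s)-a^{q'}(I_s)|\to0$ in probability.*

*Proof.* Let $b=a^q-a^{q'}$ and $Z_s=b(I_s)$, so that $|Z_s|\le1$ and $\sum_i|b_i|\le2$. By Lemma 2(d), with sums over $i\in I$,
$$\mathbf E[-\nabla Z]=\gamma\Big(pZ+\sum b_i(k_i-1)\Big),$$
$$\mathbf E[(\nabla Z)^2]=\gamma\sum b_i^2(p+k_i-1)+\gamma\,\frac{p-1}2\Big(Z^2-\sum b_i^2\Big).$$
The terms in $Z^2$ contribute negatively to $\mathbf E[\nabla(Z^2)]$. Therefore
$$\mathbf E[\nabla(Z^2)]\le4\gamma\Delta+\sum b_i^2\,\mathbf P(i\text{ is removed}).$$
Each face is removed at most once. By Lemma 6, every stopping time $\theta\le T$ thus satisfies
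$$\mathbf E[Z_\theta^2]\le Z_0^2+C\Delta/\sigma+\sum_ib_i^2=o(1).$$
We conclude by stopping when $|Z|$ first exceeds a given level. ∎

### 5.2. Layers of $G_n$

**Lemma 8.** *Along the layers of $G_n$, we have $\max_{s<T}|h_s/\beta-\tau_s|\to0$ in probability.*

*Proof.* Put
$$v_s=\frac{\Gamma(I_s)}{4P_s(N_s-1)}=\frac{a^3(I_s)}{\mu(I_s)}\,\beta\,\nabla\tau_s.$$
By Lemmas 6 and 7, it suffices to show that $Y_s=\sum_{t<s}v_t+o_{\mathbf P}(\beta)$ uniformly in $s<T$.

Lemma 2(c) gives $\mathbf E[\zeta_s\mid\mathcal F_s]\le C(\gamma_sP_s+v_s)$, so $h_T=O_{\mathbf P}(\beta)$. Recall that $\beta\to\infty$. By Lemma 6, the sums of $\zeta_s$ and of $v_s$ over the thin steps are, with high probability, an arbitrarily small multiple of $\beta$ when $\varepsilon$ is small. By (3), we may therefore fix $\varepsilon$ and consider only the thick steps.

At such a step, let $\pi_i$ be the probability of discovering $i$. Lemma 1(a) gives $\pi_i=(1+o(1))/(2u_{k_i}(N-1))$, uniformly, because $k_i=o(p)$. A discarded disk follows the peeled side with probability $1/2$. Hence
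$$\mathbf E[e]=\frac12+\frac12\sum_i\pi_i+\mathbf E[(\nabla P)^-]=\frac12+\frac12\sum_i(2k_i-1)\pi_i-\mathbf E[\nabla P].$$
Since $N=p+\sum_Ik_i$, this equals
$$\frac{(1+o(1))\Gamma(I)+p-1}{2(N-1)}-\mathbf E[\nabla P].$$
With Lemma 2(a) and (c), we obtain
$$\mathbf E[\xi_s\mid\mathcal F_s]=(1+o(1))\,v_s+O_\varepsilon(\gamma_sP_s),\qquad \mathbf E[\zeta_s^2\mid\mathcal F_s]=o(1)\,v_s+O_\varepsilon(\gamma_sP_s).$$
Also $|\xi_s|\le C\zeta_s$ at thick steps. Summing over thick steps, we deduce that, for every bounded function $\phi$,
$$\sum_{t<T}\zeta_t^2=o_{\mathbf P}(\beta),\qquad\max_{s\le T}\Big|\sum_{t<s}\phi(Y_t)(\xi_t-v_t)\Big|=o_{\mathbf P}(\beta).\tag{10}$$

*Lower bound.* We have $\nabla Y_t\ge\xi_t-C\zeta_t^2$, except at forward overflows, where $\nabla Y_t\ge\xi_t-C\zeta_t$. There are at most $h_T$ forward overflows. By the Cauchy–Schwarz inequality, the sum of $\zeta_t$ over them is at most $(h_T\sum\zeta_t^2)^{1/2}=o_{\mathbf P}(\beta)$. The lower bound follows from (10) with $\phi=1$.

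*Upper bound.* We smooth out the change of layer, a device borrowed from [BC17]. Fix $\eta\in(0,1/6)$. Choose a smooth function $\chi$ with $\chi(x+1)=\chi(x)+1$ and $0\le\chi'\le1+3\eta$, such that $\chi'$ vanishes within distance $\eta$ of the integers.

If $\chi'(Y_t)\ne0$, then any step that is not ordinary has $\zeta_t\ge\eta$. Taylor's formula therefore gives
$$\nabla\chi(Y_t)\le\chi'(Y_t)\,\xi_t+C_\eta\zeta_t^2.$$
The difference $\chi(x)-x$ is bounded, and $|\nabla\chi(Y_t)|\le C\zeta_t$ at thin steps. So (10) with $\phi=\chi'$ gives the upper bound up to a factor $1+3\eta$, and $\eta$ is arbitrary. ∎

### 5.3. Layers of $M_n$

**Lemma 9.** *Along the layers of $M_n$, we have $\max_{s<T}|r_s/\alpha-\tau_s|\to0$ in probability.*

*Proof.* We first compute the mean decrease of $H$ in one step. Deleting a bridge does not change $H$. Suppose that a face of half-degree $k$ is discovered, and put $p'=p+k-1$. The new disk is uniform, so the distances to the target along its outer face form, up to a shift, a uniform bridge $B$ of length $2p'$.

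The former boundary consists of $2p$ consecutive corners of the new one. A shortest path from the target to the former boundary does not use the deleted edge. Hence $H$ decreases by $\min_{t\le2p-1}B_t-\min_{t\le2p'}B_t$.

Kac's formula [Kac54] states that $\mathbf E[-\min_{t\le m}B_t]=\sum_{t=1}^m\mathbf E[B_t^-]/t$ for exchangeable increments. The mean decrease is therefore
$$\sum_{t=2p}^{2p'}\frac{\mathbf E[B_t^-]}{t}=\sum_{t=1}^{2k-2}\frac{\mathbf E[B_t^+]}{2p'-t}.\tag{11}$$

This is at most $Ck^{3/2}/p$ if $k\le p$, and at most $C\sqrt k$ if $k>p$. The face is discovered with probability at most $C\gamma\sqrt{k(p+k)}$. By (8), we thus always have $\mathbf E[-\nabla H_s\mid\mathcal F_s]\le C\alpha\nabla\tau_s$.

At a thick step, the first $t\le2k$ increments of $B$ are within total variation $O(t/p)$ of those of a simple random walk $\mathsf S$. Since $\mathbf E[B_t^2]\le t$, it follows that $\mathbf E[B_t^+]=(1+o(1))\mathbf E[\mathsf S_t^+]$. Now $\mathbf E[\mathsf S_{2j-1}^+]=\mathbf E[\mathsf S_{2j}^+]=ju_j$, and by induction
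$$2\sum_{j=1}^{k-1}ju_j=\frac43k(k-1)u_k.$$
Multiplying (11) by $(1+o(1))/(2u_k(N-1))$ and summing over the faces, we get
$$\mathbf E[-\nabla H_s\mid\mathcal F_s]=(1+o(1))\frac{\sigma^2(I_s)}{3P_s(N_s-1)}=(1+o(1))\,\alpha\nabla\tau_s.$$

Let $\bar\tau$ be the compensator of $(H_0-H_s)/\alpha$. By Lemma 6, $\max_{s\le T}|\bar\tau_s-\tau_s|\to0$ in probability. Moreover $\bar\tau_T$ is tight and its largest increment tends to $0$. It remains to show that the adapted process $Z_s=r_s/\alpha-\bar\tau_s$ is small.

Put $\bar\omega=\omega/\alpha$. By (4), the variable $E_s=(H_0-H_s-r_s)/\alpha$ lies in $[0,\bar\omega]$, and $\nabla r_s/\alpha\le2\bar\omega$. By construction, $\mathbf E[\nabla Z_s+\nabla E_s\mid\mathcal F_s]=0$.

Fix $x,\eta\in(0,1)$ and $L>0$. Let $\theta$ be the first time $s$ that $s=T$, or $|Z_s|>x$, or $\bar\tau_{s+1}>L$, or $\nabla\bar\tau_s>\eta$. This is a stopping time. The total variation of $Z$ up to $\theta$ is at most $\mathcal V=2L+1+2\bar\omega$. Since $Z_0=0$ and $Z$ is adapted,
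$$\mathbf E[Z_\theta^2]=\mathbf E\sum_{s<\theta}\big(2Z_s\nabla Z_s+(\nabla Z_s)^2\big)=\mathbf E\sum_{s<\theta}\big(-2Z_s\nabla E_s+(\nabla Z_s)^2\big).$$

Summation by parts gives $|\sum_{s<\theta}Z_s\nabla E_s|\le2\bar\omega\mathcal V$. Also $\sum_{s<\theta}(\nabla Z_s)^2\le(2\bar\omega+\eta)\mathcal V$. By Lemma 4(a),
$$\limsup_n\mathbf P(|Z_\theta|>x)\le\eta(2L+1)/x^2.$$
We conclude by letting $\eta\to0$ and then $L\to\infty$. ∎

### 5.4. From a target vertex to a target face

*Proof of Proposition 3.* Run the exploration towards the target face, with its time $T$. Run also the exploration towards an independent uniform vertex $v$, with the same algorithm.

The map $M_n$ has $2+\sum_i(k_i-1)$ vertices, and $a^2(I_{T-1})\ge\delta$. So, given $M_n$, the vertex $v$ belongs to $\mathfrak m_{T-1}$ with probability at least $\delta/2$. On this event, the two explorations agree up to time $T-1$ and peel the same edge at the next step, and the stopping time of the second one is at least $T$.

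Consequently, any event that concerns the first exploration before time $T$ has probability at most $2/\delta$ times that of the corresponding event for the second one. Lemmas 7, 8 and 9, for $s<T$, thus hold for the target face. So does the bound on $\max_{s<T}\nabla\tau_s$.

On the same event, let $I_T^v$ be the set of inner faces of the second exploration at time $T$. Then $I_T$ is empty, or equals $I_T^v$, or equals $I_{T-1}\setminus I_T^v$. Hence Lemma 7 gives (a) at time $T$ as well.

Finally, $\omega$ is at most the largest diameter of a face, which is $o(\alpha)$ in probability. Parts (b) and (c) for $s<T$ follow from (2) and (4). At the last step, $A/\beta$, $H/\alpha$ and $\tau$ all change by $o(1)$ in probability. ∎

## Appendix. Proof of the one-step formulae

*Proof of Lemma 1.* Put $b_k=\binom{2k-1}{k}=4^ku_k/2$. By Tutte's formula [Tut62], the number of untargeted disks with state $(p,I)$ is
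$$\binom{2p}{p}\prod_{i\in I}b_{k_i}\cdot z(p,I),\qquad z(p,I)=\frac{p\,(N-1)!}{(N-|I|+1)!},$$
with $z(0,I)=\mathbf 1_{\{I=\emptyset\}}$.

Deleting the root edge is a bijection from the disks in which face $i$ is discovered onto the disks with state $(p',I\setminus\{i\})$, where $p'=p+k_i-1$. It preserves the number of vertices. The ratio of the counts is
$$\frac{u_{p'}}{2u_{k_i}u_p}\cdot\frac{p'}{p(N-1)},$$
which is the first formula in (a).

Let $t_i$ be commuting variables with $t_i^2=0$, and write $t_I=\prod_{i\in I}t_i$. Let $R$ solve $R=x+\sum_it_iR^{k_i}$. By Lagrange inversion, for $a\ge1$ and $N_a=a+\sum_{i\in I}k_i$,
$$[t_I]R^a=\frac{a\,(N_a-1)!}{(N_a-|I|)!}\,x^{N_a-|I|}.$$
Set $x=1$ after differentiating. Comparing coefficients, we obtain
$$z(j,I)=[t_I]\Big(\frac{R^{j+1}}{j+1}-\sum_i\frac{k_i\,t_i}{j+k_i}R^{j+k_i}\Big),$$
$$z(j,I\sqcup\{i\})=\frac{j}{j+k_i}[t_I]R^{j+k_i},\qquad z(j,I\sqcup\{i,i'\})=j\,[t_I]R^{j+k_i+k_{i'}-1}\partial_xR.$$
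For both kinds of target, the number of targeted disks is obtained by replacing $z(p,I)$ with
$$\frac{p}{p+\ell}[t_S]R^{p+\ell}=\frac{p\,(N-1)!}{(N-|S|)!}.$$

Let $j'=p-1-j$. A bridge joins a discarded disk of half-perimeter $j$ to a targeted disk of half-perimeter $j'$, in one of two orders. The ratio of the binomial factors is $2\binom{2j}{j}\binom{2j'}{j'}/\binom{2p}{p}=\mathbf P(J=j)/(2u_p)$. Summing over the ways to share the faces amounts to multiplying one of the three series above by $\frac{j'}{j'+\ell}R^{j'+\ell}$.

With the first series, the resulting probability is
$$\gamma\,\mathbf P(J=j)\,\frac{j'}{j'+\ell}\Big(\frac{(p+\ell)(N-1)}{j+1}-\sum_{i\in S}\frac{k_i(p+\ell+k_i-1)}{j+k_i}\Big).\tag{12}$$
We substitute $N-1=p+\ell-1+\sum_Sk_i$ and use the identity
$$(p+\ell)(j+k)-(j+1)(p+\ell+k-1)=(k-1)(j'+\ell).$$
This gives (b). The second series gives (c). The third gives (d), since $R^{a-1}\partial_xR=a^{-1}\partial_xR^a$.

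It remains to prove the identity in (a). The Catalan recursion gives $\mathbf E[1/(J+1)]=2u_p$. Take $\ell=0$ and $I=\{i\}$. Summing (12) over $j$ gives $1-\gamma p'\,\mathbf E[k_i/(J+k_i)]$. The complementary probability is $\gamma p'u_{p'}/u_{k_i}$, which proves the identity. ∎

*Proof of Lemma 2.* (a) By Lemma 1, a face $i\in S$ of half-degree $k$ contributes to $\mathbf E[\nabla f(P)]$, with $p'=p+k-1$, the term
$$\gamma\,\mathbf E\Big[\frac{k}{J+k}\Big(p'\big(f(p')-f(p)\big)+\frac{(k-1)J'}{J+1}\big(f(J')-f(p)\big)\Big)\Big].$$
The inner bracket equals
$$F(p')-F(p)-(k-1)\frac{F(p)-F(J')}{J+1}=(k-1)(J+k)\,F[J',p,p'].$$
The remaining contribution is that of $\kappa_J$.

(b) For $f=f_L$, the function $F''(x)=\frac34L^2x^{-1/2}(x+L)^{-5/2}$ is positive and decreasing. The term of face $i$ is $k_i(k_i-1)/(J+k_i)$ times the difference between the slopes of $F$ on $[p,p+k_i-1]$ and on $[J',p]$. It is thus nonnegative and non-decreasing in $k_i$, so we may replace $k_i$ by $k_i\wedge k$.

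The divided difference is then at least $F''(p+k)/2$. This is at least $c(L(p+k))^{-1/2}$ when $p,k\le L$. For the last term, $\kappa_J\le p(p+\ell)$, and concavity of $f_L$ gives $(f_L(p)-f_L(J'))/(J+1)\le1/p$.

(c) A face of $S$ with half-degree $k$ is discovered with probability at most $C\gamma\sqrt{k(p+k)}$, and then $\zeta\le\min\{1,k/p\}$. The discovery of the target contributes at most $\gamma(p+\ell)$.

For a bridge, $\zeta\le2(j+1)/p$. By Lemma 1(b), bridges contribute to $\mathbf E[\zeta]$ at most
$$2\gamma\Big(p+\ell+\sum_{i\in S}k_i\,\mathbf E\Big[\frac{k_i}{J+k_i}\Big]\Big),$$
and $\mathbf E[k/(J+k)]\le C\sqrt{k/(p+k)}$. When $\ell=0$, they contribute to $\mathbf E[\zeta^2]$ at most $4\gamma(p+\sigma^2/p)$. Both bounds follow.

(d) For $\ell=0$, add the probabilities in Lemma 1(a) and (c), and use Lemma 1(d) with $\mathbf E[J]=(p-1)/2$. For $\ell\ge1$, put $x=J/(J+k_i)$ and $y=J'/(J'+\ell)$. Counting the discovery of the target as a removal, face $i$ is removed with probability
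$$\gamma\,\mathbf E\big[(p+k_i-1)(1-x)+(p+\ell-1)(1-y)+(p+\ell+k_i-1)\,xy\big].$$
If $\ell<p$, this is at least $\gamma p$, because $(1-x)+(1-y)+xy\ge1$. If $\ell\ge p$, it is at least $\gamma(p+\ell-1)/2$, because $y\le1/2$. ∎
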